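\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\inner}[2]{\left\langle#1,#2\right\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Ancient free boundary csf in arbitrary codimension]{Classification of ancient free boundary curve shortening flows in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the unit ball in $\R^n$ carries exactly one non-stationary ancient free boundary curve shortening flow, up to rotation and time translation. No convexity, embeddedness, planarity or length bound is assumed. In any smooth bounded convex domain in $\R^n$, we show that every two boundary points are joined by an ancient solution, and that ancient solutions are determined by their endpoints at early times, though not always at later ones.
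\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A curve evolves by curve shortening flow if its velocity is its curvature vector. The ancient solutions, which have existed for an infinite time, are the models for singularities of this flow, and they tend to be rigid. The convex planar ones were determined by Daskalopoulos--Hamilton--\v Se\v sum \cite{DHS} and Bourni--Langford--Tinaglia \cite{BLT}, and the embedded planar ones of finite entropy by Choi--Seo--Su--Zhao \cite{CSSZ}.

In the \emph{free boundary problem}, the curve is an arc in a domain $\Omega$ whose endpoints slide along $\pd\Omega$ and meet it at right angles. The stationary solutions are the \emph{critical chords}, that is, the segments which are normal to $\pd\Omega$ at both ends. Extending work of Stahl \cite{Stahl1,Stahl2}, Langford and Zhu \cite{LZ} proved that an embedded arc in a convex planar domain tends either to a critical chord or to a round half-point. In higher codimension there is no avoidance principle and embeddedness can be lost. Nguyen and Vogiatzi \cite{NV} have studied that case under an entropy bound.

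Bourni and Langford \cite{BL} showed that the disc carries exactly one non-stationary \emph{convex} ancient solution, up to rotation and time translation. It comes out of a diameter and contracts to a boundary point. Their theorem was extended to convex hypersurfaces in the ball \cite{BLball} and, by Bourni--Burns--Catron \cite{BBC}, to convex curves in convex planar domains. Bourni and Franz \cite{BF}, following Choi--Mantoulidis \cite{CM}, classified those ancient flows of hypersurfaces which converge backwards to a free boundary minimal hypersurface at a sufficiently fast rate. They raise the problem of classification when backwards convergence is not assumed.

We shall remove every hypothesis on the solution from the theorem of \cite{BL}, including the one on its codimension. By an \emph{arc} in $\Omega\subset\R^n$ we mean any smooth immersion of a compact interval into $\overline\Omega$ which meets $\pd\Omega$ orthogonally at its endpoints. A \emph{solution} is a smooth family of arcs $\gamma(\cdot,t)$, with images $\Gamma_t$, such that $\pd_t\gamma$ equals the curvature vector $\kappa$.

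\begin{theorem}\label{thm:ball}
Let $n\ge2$. An ancient solution to free boundary curve shortening flow in the unit ball $B^n$ is either a stationary diameter or, after a rotation and a time translation, the Bourni--Langford solution in $B^2\times\{0\}$.
\end{theorem}

The symmetry of the ball enters only at the last step of the proof, and we obtain the following for all smooth bounded convex domains. Here $L$ denotes length, and a family \emph{subconverges} to a class of curves if every sequence of times has a subsequence along which it converges smoothly to a member of the class.

\begin{theorem}\label{thm:general}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex domain with smooth boundary.
\begin{enumerate}[\upshape(i)]
\item Any two distinct points of $\pd\Omega$ are the endpoints of a timeslice of an ancient solution.
\item Each timeslice of an ancient solution is embedded, its normal hyperplanes foliate $\Omega$, and it satisfies
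\[
L\le\diam\Omega\quad\text{and}\quad|\kappa|\le C(\Omega)/L\,.
\]
\item Every ancient solution subconverges to critical chords as $t\to-\infty$. Its maximal extension either does the same as $t\to+\infty$, or contracts to a point $z\in\pd\Omega$ at a finite time $\omega$, in which case $(\Gamma_t-z)/\sqrt{2(\omega-t)}$ subconverges to unit semicircles.
\item There is $\delta(\Omega)>0$ such that two solutions on $(-\infty,0]$ which satisfy $|\kappa|\le\delta$ and have the same endpoints at time zero coincide.
\item Suppose that $\ell(p,q)\doteqdot|p-q|$ is a Morse function on the pairs of distinct points of $\pd\Omega$. Then every ancient solution converges to a single critical chord as $t\to-\infty$. Modulo time translation, the non-stationary solutions which emanate from a chord of index $k$ are in one-to-one correspondence with the sphere $S^{k-1}$.
\end{enumerate}
\end{theorem}

By (iii), every ancient solution obeys the curvature bound in (iv) up to some time. So it is determined, in the sense of (iv), by its endpoints at any one sufficiently early time, however degenerate the critical chords may be. (We do not claim that the limits in (iii) are unique in that generality.) Part (v) gives a complete list in the nondegenerate case. In an ellipsoid with distinct semi-axes, for instance, the non-stationary ancient solutions are parametrized by $S^{2n-3}\sqcup S^{2n-4}\sqcup\dots\sqcup S^{n-2}$.

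In the ball, Theorem \ref{thm:ball} shows that the solution in (i) is unique, since the distance between the endpoints of the Bourni--Langford solution is strictly decreasing. Together with (iv), this suggests that it should be unique in every convex domain. That is false.

\begin{theorem}\label{thm:example}
For each $n\ge3$ there are smooth, uniformly convex domains, arbitrarily $C^1$-close to $B^n$, which carry two distinct ancient solutions with the same endpoints at time zero.
\end{theorem}

Our replacement for convexity of the solution comes from a simple observation. If $x\in\Omega$, then convexity of $\Omega$ prevents a critical point of $|\gamma-x|^2$ from passing through an endpoint of the arc. So the number of critical points cannot increase, whatever the codimension. A length estimate which is independent of the initial data shows that ancient solutions are almost straight at early times, and hence that this number is one.

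Parts (i)--(v) of Theorem \ref{thm:general} follow from Propositions \ref{prop:existence}, \ref{prop:backwards}, \ref{prop:forwards}, \ref{prop:uniqueness} and \ref{prop:Morse}. Theorem \ref{thm:ball} is deduced in \S\ref{ssec:uniqueness} and Theorem \ref{thm:example} is proved in \S\ref{sec:example}.

\section{Existence}

We shall flow a family of arcs, one for each pair of boundary points, and show by a degree argument that every pair is still attained after an arbitrarily long time. The estimates needed to pass to the limit will be used again in \S\ref{sec:uniqueness}.

\subsection{Preliminaries}\label{ssec:prelim}

Fix $\Omega$ as in Theorem \ref{thm:general}. Let $N$ be the outward unit normal to $\pd\Omega$, let $S=DN\ge0$ be the shape operator, and let $d$ be the distance to $\pd\Omega$, which is concave on $\overline\Omega$. Choose $\rho>0$ so that each boundary point is touched from inside by a ball of radius $\rho$. Then $S\le\rho^{-1}$ and $d$ is smooth on $\{d\le\rho/2\}$. Set $\Lambda\doteqdot2\diam\Omega$.

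Given an arc from $p$ to $q$, let $s\in[0,L]$ be the arclength from $p$, and write $T\doteqdot\gamma_s$ and $E\doteqdot\int|\kappa|^2ds$. Thus $T=-N$ at $p$ and $T=N$ at $q$. Along a solution we have $\pd_t\,ds=-|\kappa|^2ds$, so that $L'=-E$, and
\begin{equation}\label{eq:basic}
\pd_t\pd_s=\pd_s\pd_t+|\kappa|^2\pd_s\,,\qquad(\pd_t-\pd_s^2)f(\gamma)=-D^2f(T,T)
\end{equation}
for smooth $f$. If $\nabla$ denotes the normal part of the derivative, then $\pd_tT=\nabla_s\kappa$, and hence
\begin{equation}\label{eq:kappa}
\nabla_t\kappa=\nabla_s^2\kappa+|\kappa|^2\kappa\,,\qquad\nabla_s\kappa=-S\kappa\ \text{ at }p\,,\qquad\nabla_s\kappa=S\kappa\ \text{ at }q\,.
\end{equation}
The strong maximum principle, applied to affine functions which support $\Omega$, shows that interior points of the arc cannot touch $\pd\Omega$ after the initial time.

Arcs near a given one can be written as $x\mapsto\Psi(x,u(x))$, where $\Psi:[0,1]\times B_r^{n-1}\to\R^n$ is a tubular chart which takes $\{0,1\}\times B^{n-1}_r$ into $\pd\Omega$, with $\pd_x\Psi$ normal to $\pd\Omega$ there. Up to reparametrization, the flow becomes
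\begin{equation}\label{eq:graph}
u_t=a(x,u,u_x)u_{xx}+b(x,u,u_x)\,,\qquad u_x(0,t)=u_x(1,t)=0\,,
\end{equation}
with a \emph{scalar} coefficient $a>0$. Schauder theory for the Neumann problem \cite{LSU} applies to each component and gives the following standard facts (cf.\ \cite{Stahl1,NV}).
\begin{itemize}
\item Each arc with interior in $\Omega$ has a unique maximal evolution. It is of class $C^{2+\alpha,1+\alpha/2}$ up to the initial time and depends continuously on the arc.
\item Bounds for $|\kappa|$, $L$ and $1/L$ imply bounds for all derivatives of $\kappa$ away from the initial time. (They bound $u_t$ and $u_{xx}$ in suitable charts, so that the coefficients of \eqref{eq:graph} are H\"older continuous.) Solutions can therefore be continued, and sequences of solutions have smoothly convergent subsequences, as long as such bounds hold. The estimates are uniform when $\Omega$ is dilated by large factors.
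\end{itemize}

\subsection{Tautness and barriers}

Borrowing a term from Carter and West \cite{CW}, we call an arc with interior in $\Omega$ \emph{taut} if
\begin{equation}\label{eq:taut}
\inner{x-\gamma}{\kappa}<1\quad\text{whenever}\quad x\in\Omega\ \text{ and }\ \inner{x-\gamma}{T}=0\,.
\end{equation}
Given $x\in\Omega$, set $w\doteqdot\inner{\gamma-x}{T}=\frac12\pd_s|\gamma-x|^2$. Convexity of $\Omega$ gives
\begin{equation}\label{eq:signs}
w(0)<0<w(L)
\end{equation}
on any arc. Since $w_s=1-\inner{x-\gamma}{\kappa}$, the arc is taut if and only if each $w$ has exactly one zero and this zero is simple. In other words, the normal hyperplanes foliate $\Omega$.

\begin{lemma}\label{lem:taut}
Tautness is preserved by the flow. A taut arc is embedded and satisfies
\begin{equation}\label{eq:taut bounds}
|\kappa|\le\frac1d\,,\qquad\text{and}\qquad\pd_s^2d(\gamma)\le\frac2\rho\quad\text{wherever }d\le\frac\rho2\,.
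\end{equation}
\end{lemma}
\begin{proof}
Fix $x\in\Omega$. By continuity, $w$ has exactly one zero for a short time. By \eqref{eq:basic}, it solves $w_t=w_{ss}+|\kappa|^2w$. Since $w$ never vanishes at the endpoints, Sturm's theorem \cite{Angenent} says that its number of zeros is non-increasing and drops whenever there is a multiple zero. By \eqref{eq:signs}, the number cannot drop below one. This proves the first claim.

A self-intersection at $x\in\Omega$ would give two zeros of $w$. Moreover, $|\gamma-x|$ is maximized at an endpoint for each $x\in\Omega$, and letting $x\to p$ shows that $p\ne q$. So the arc is embedded.

The first inequality follows by taking $x=\gamma+r\kappa/|\kappa|$, $r<d$, in \eqref{eq:taut}. For the second, note that $\Omega$ contains the ball of radius $\rho$ about $\gamma+(\rho-d)Dd$. At interior points of the arc, this ball contains $x\doteqdot\gamma+(\rho-d)(Dd)^\perp$. So $(\rho-d)\inner{Dd}{\kappa}<1$, while $\pd_s^2d(\gamma)\le\inner{Dd}{\kappa}$ by concavity.
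\end{proof}

To control the curvature near $\pd\Omega$, we need a lower barrier for $d$. It will be a multiple of
\[
\psi\doteqdot\frac{s(L-s)}{L}\,.
\]
The argument is a one-point variant of the distance comparison principles of Huisken \cite{Huisken} and Langford--Zhu \cite{LZ}. Note that $d/\psi\to1$ at the endpoints of any arc.

\begin{lemma}\label{lem:turning}
There are $h_0\in(0,1)$ and $\theta_0,L_0>0$, depending only on $\Omega$, with the following property. Suppose that an arc has $L\le\Lambda$ and that $\min(d/\psi)\le h_0$, the minimum being attained at $s=a$. Then
\[
\theta_1\doteqdot\int_0^a|\kappa|\,ds\quad\text{and}\quad\theta_2\doteqdot\int_a^L|\kappa|\,ds
\]
are both at least $\theta_0$. If $L\le L_0$, then both are at least $3/2$.
\end{lemma}
\begin{proof}
By symmetry, it suffices to treat $\theta_1$. Take $h_0\doteqdot\min\{\frac{\rho}{4(\rho+\Lambda)},\frac1{20}\}$. At $y\doteqdot\gamma(a)$ we have $d\le h_0\Lambda\le\rho/4$, and the first derivative test gives $|\inner{Dd(y)}{T(a)}|\le h_0$. Hence $|\inner{Dd(y)}{T(s)}|\le h_0+\theta_1$ for $s\le a$. The point $z\doteqdot p+\rho T(0)$ satisfies $z-y=\rho T(0)-\int_0^aT\,ds$, so concavity gives
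\[
\rho=d(z)\le d(y)+\inner{Dd(y)}{z-y}\le\frac\rho4+(\rho+\Lambda)(h_0+\theta_1)\,.
\]
Thus $\theta_1\ge\theta_0\doteqdot\frac{\rho}{2(\rho+\Lambda)}$. If $L$ is small, then $T(0)=Dd(p)=Dd(y)+O(L)$, so that $\theta_1\ge\arccos h_0-O(L)\ge3/2$.
\end{proof}

Since $T(L)=-T(0)+O(L)$, we may decrease $L_0$ so that every arc with $L\le L_0$ satisfies
\begin{equation}\label{eq:short}
LE\ge\Big(\int|\kappa|\,ds\Big)^2\ge9\,.
\end{equation}

\begin{lemma}\label{lem:barrier}
If a solution initially satisfies $L\le\Lambda$ and $d\ge c_0\psi$, where $c_0>0$, then $d\ge c\psi$ at all later times, where $c=c(\Omega,c_0)\in(0,1)$.
\end{lemma}
\begin{proof}
Set $\beta\doteqdot3/(L_0\theta_0^2)$, $c\doteqdot\frac12\ee^{-\beta\Lambda}\min\{c_0,h_0\}$ and $h(t)\doteqdot c\,\ee^{\beta L(t)}$. We claim that $d/\psi>h$. If not, equality is first reached at an interior point $s=a$, to which Lemma \ref{lem:turning} applies. Set $b\doteqdot L-a$, and let $E_1$ and $E_2$ be the integrals of $|\kappa|^2$ over the two subarcs. At a fixed point of the parameter interval, $\pd_ta=-E_1$ and $\pd_tb=-E_2$. Since $\psi=ab/(a+b)$, $\psi_{ss}=-2/L$ and $(\pd_t-\pd_s^2)d\ge0$, we obtain
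\[
0\ge(\pd_t-\pd_s^2)(d-h\psi)\ge h\left(\beta E\psi+\frac{b^2E_1+a^2E_2}{L^2}-\frac2L\right).
\]
Now $E_1\ge\theta_1^2/a$ and $E_2\ge\theta_2^2/b$. If $L\ge L_0$, then the first term in the bracket is at least $\beta\theta_0^2>2/L$. If $L\le L_0$, then the second is at least $\frac9{4L}$, because $b^2/a+a^2/b\ge L$. Both cases are impossible.
\end{proof}

\begin{proposition}\label{prop:curvature}
Suppose that a solution is initially taut, with $L\le\Lambda$, $d\ge c_0\psi$ and $|\kappa|L\le C_0$. Then $|\kappa|L\le C(\Omega,c_0,C_0)$ at all later times. In particular, if the maximal time is finite, then $L\to0$ at that time.
\end{proposition}
\begin{proof}
By symmetry, we only consider $s\le L/2$, where Lemma \ref{lem:barrier} gives $cs/2\le d\le s$. Set
\[
s_1\doteqdot\min\Big\{\frac12,\frac{c\rho}{8\Lambda}\Big\}L\quad\text{and}\quad s_0\doteqdot\frac{cs_1}8\,.
\]
For $s\ge s_0$, the estimate follows from $|\kappa|\le1/d$. For $s\le s_0$, set $u\doteqdot\pd_sd(\gamma)$. Taylor's theorem and \eqref{eq:taut bounds} give
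\[
\frac{cs_1}2\le d(\gamma(s_1))\le s_0+u(s)(s_1-s)+\frac{s_1^2}\rho\le\frac{cs_1}4+u(s)(s_1-s)\,,
\]
so that $u\ge c/4$. We can now argue in the manner of Ecker and Huisken \cite{EH}. On $\{0\le s\le s_0(t)\}$, consider
\[
f\doteqdot\frac{L\,\ee^{2d/\rho}|\kappa|}{v}\,,\quad\text{where}\quad v\doteqdot u-\frac c8\in\Big[\frac c8,1\Big].
\]
This is bounded at the initial time and at $s=s_0$. At $s=0$ we have $u=1$ and $u_s=0$, so \eqref{eq:kappa} gives $\pd_s\log f\ge1/\rho$ if $f>0$. Hence there is no positive maximum at $s=0$.

It remains to consider an interior point at which $f$ attains a positive maximum over all earlier times. By \eqref{eq:basic} and \eqref{eq:kappa},
\[
(\pd_t-\pd_s^2)|\kappa|\le|\kappa|^3,\quad(\pd_t-\pd_s^2)v\ge|\kappa|^2u-C(|\kappa|+1)\,,\quad(\pd_t-\pd_s^2)d\le C\,.
\]
At the maximum, $\pd_s\log|\kappa|=\pd_s\log v-2u/\rho$, and $|\pd_s\log v|\le C(|\kappa|+1)$. Since $L'\le0$, we find
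\begin{align*}
0\le(\pd_t-\pd_s^2)\log f&\le|\kappa|^2\Big(1-\frac uv\Big)+(\pd_s\log|\kappa|)^2-(\pd_s\log v)^2+C(|\kappa|+1)\\
&\le-\frac c8|\kappa|^2+C(|\kappa|+1)\,.
\end{align*}
So $|\kappa|$, and with it $f$, is bounded at that point.
\end{proof}

\subsection{Old-but-not-ancient solutions}

Let $M\doteqdot\{(p,q)\in\pd\Omega\times\pd\Omega:p\ne q\}$. Our initial arcs are segments with a small hook at each end.

\begin{lemma}\label{lem:initial}
There is a smooth family of taut arcs $\Gamma^{p,q}$ from $p$ to $q$, $(p,q)\in M$, which satisfy $L\le2|p-q|$, $d\ge c_0\psi$ and $|\kappa|L\le C_0$, with positive constants depending only on $\Omega$.
\end{lemma}
\begin{proof}
Fix a smooth concave function $\chi:[0,\infty)\to[0,1]$ with $\chi(0)=0$ and $\chi=1$ on $[1,\infty)$. Given unit vectors $A$ and $v$ at an angle $\Theta<\pi$, let $T_{A,v}(\sigma)$ be the result of turning $A$ towards $v$ through the angle $\Theta\chi(\sigma)$. This is smooth in $(A,v,\sigma)$. Set $P(A,v)\doteqdot\int_0^1T_{A,v}\,d\sigma$.

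Let $A\doteqdot-N(p)$, $B\doteqdot N(q)$ and $\e\doteqdot\eta|p-q|$, where $\eta=\eta(\Omega)>0$ is small. By convexity, $A$ and $B$ make angles of at most $\pi/2$ with $q-p$. So the map
\[
y\mapsto q-p-\e P(A,y/|y|)-\e P(B,y/|y|)
\]
sends the closed ball of radius $2\e$ about $q-p$ into itself with Lipschitz constant $O(\eta)$. Its fixed point $y$ depends smoothly on $(p,q)$. Set $v\doteqdot y/|y|$ and $L\doteqdot|y|+2\e$, and let $\Gamma^{p,q}$ be the curve which starts at $p$ and has unit tangent
\[
T(s)\doteqdot\begin{cases}T_{A,v}(s/\e)&\text{for }0\le s\le\e\,,\\ v&\text{for }\e\le s\le L-\e\,,\\ T_{B,v}((L-s)/\e)&\text{for }L-\e\le s\le L\,.\end{cases}
\]
It ends at $q$ and is orthogonal to $\pd\Omega$ at both ends. The bounds for $L$ and $|\kappa|L$ are clear.

We check the remaining properties on the first hook; the second is treated in the same way. Write $T=\cos\theta\,A+\sin\theta\,A'$, where $A'\perp A$ is a unit vector, $\theta(s)=\Theta\chi(s/\e)$ and $\Theta\le\frac\pi2+O(\eta)$. The height $h\doteqdot\inner{\gamma-p}{A}$ is concave in $s$, and $h(\e)/\e=\int_0^1\cos(\Theta\chi)\,d\sigma\ge c_1$ for small $\eta$, where $c_1>0$ depends only on $\chi$. So $h\ge c_1s$. If $\eta$ is so small that $\e\le\rho c_1$, then
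\[
|\gamma-(p+\rho A)|^2\le\rho^2+s^2-2\rho h\le\rho^2-\rho c_1s\,.
\]
The hook therefore lies in the interior ball at $p$, and $d\ge c_1s/2$ on it. By concavity, $d\ge c_1\e/2$ on the middle segment. This proves that $d\ge c_0\psi$.

Condition \eqref{eq:taut} needs checking only where $s>0$ and $\theta'>0$. There $\kappa=\theta'\nu$, with $\nu=-\sin\theta\,A+\cos\theta\,A'$. If $x\in\Omega$ lies in the normal hyperplane, then
\[
0<\inner{x-p}{A}=h-\inner{x-\gamma}{\nu}\sin\theta\,.
\]
Also $\theta'h\le\sin\theta$, since $(\sin\theta-\theta'h)'=-\theta''h\ge0$. Hence $\inner{x-\gamma}{\kappa}<\theta'h/\sin\theta\le1$.
\end{proof}

\subsection{Taking the limit}

\begin{proposition}\label{prop:existence}
For every $(p,q)\in M$ there is a solution on $(-\infty,0]$ whose endpoints at time zero are $p$ and $q$.
\end{proposition}
\begin{proof}
Let $M^+=M\cup\{*\}$ be obtained from $\pd\Omega\times\pd\Omega$ by collapsing the diagonal to a point $*$. For $z\in M$, evolve $\Gamma^z$ from time zero. Let $\Phi_t(z)$ be its pair of endpoints at time $t$ if it still exists at that time; this pair lies in $M$ by Lemma \ref{lem:taut}. Otherwise set $\Phi_t(z)\doteqdot*$, and set $\Phi_t(*)\doteqdot*$.

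The map $\Phi:M^+\times[0,\infty)\to M^+$ is continuous. Where $\Phi\ne*$, this is continuous dependence on the initial data. If the solution out of $\Gamma^z$ no longer exists at time $t$, then its length is arbitrarily small at some earlier time, by Proposition \ref{prop:curvature}. Nearby solutions are then also short at that time, and they remain short. Continuity at $\{*\}\times[0,\infty)$ follows from $L\le2|p-q|$.

So $\Phi_t$ is homotopic to the identity. The fundamental class of $\pd\Omega\times\pd\Omega$ defines a class in $H_{2n-2}(M^+;\mathbb Z_2)$ whose image in $H_{2n-2}(M^+,M^+\setminus\{z\};\mathbb Z_2)$ is non-zero for each $z\in M$. Since $\Phi_t$ fixes this class, it cannot omit any point of $M$.

After translating time, we obtain for each $j$ a solution on $[-j,0]$ with endpoints $p$ and $q$ at time zero. It satisfies $|p-q|\le L\le\Lambda$ and, by Proposition \ref{prop:curvature}, $|\kappa|\le C/|p-q|$. A subsequence converges to the required ancient solution.
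\end{proof}

\section{Uniqueness}\label{sec:uniqueness}

We now consider an arbitrary ancient solution $\{\Gamma_t\}_{t\in(-\infty,\omega)}$ in $\Omega$, extended to its maximal time $\omega\le\infty$.

\subsection{Backwards convergence}

We first bound the length. The proof is a weighted length computation in the style of Brakke \cite{Brakke}, with a weight which vanishes identically at the starting time.

\begin{lemma}\label{lem:length}
Every ancient solution satisfies $L\le\Lambda$.
\end{lemma}
\begin{proof}
Place the origin in $\Omega$ and set $R\doteqdot\diam\Omega$. Choose a smooth convex function $\varphi$ which vanishes on $(-\infty,0]$ and satisfies $0\le\varphi'\le1$ and $\varphi(r)\ge r-1$. Given $t_0$, set
\[
f\doteqdot\varphi\big(|\gamma|^2+2(t-t_0)-R^2\big)\ge0\,.
\]
The argument of $\varphi$ solves the heat equation, so $f_t\le f_{ss}$. Since $|f_s|\le2R$,
\[
\frac d{dt}\int f\,ds\le\int f_{ss}\,ds\le4R\,.
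\]
As $f=0$ at time $t_0$, it follows that
\[
\big(2(t-t_0)-R^2-1\big)L(t)\le\int_{\Gamma_t}f\,ds\le4R(t-t_0)\,.
\]
Divide by $t-t_0$ and let $t_0\to-\infty$.
\end{proof}

\begin{proposition}\label{prop:backwards}
Every ancient solution is taut, and hence embedded. It satisfies $L\le\diam\Omega$, $d\ge c(\Omega)\psi$ and $|\kappa|L\le C(\Omega)$, and it subconverges to critical chords as $t\to-\infty$.
\end{proposition}
\begin{proof}
Fix $t_*<\omega$. By Lemma \ref{lem:length}, $\int_{-\infty}^{t_*}E\,dt\le\Lambda$. Set $F\doteqdot\int|\nabla_s\kappa|^2ds$. From \eqref{eq:kappa},
\[
E'=-2F+\int|\kappa|^4ds+2\sum_{\pd\Gamma_t}\inner{S\kappa}{\kappa}\le-2F+\Big(E+\frac4\rho\Big)\max|\kappa|^2\,,
\]
while $\max|\kappa|^2\le E/L+2\sqrt{EF}$. Since $L\ge L(t_*)$ for $t\le t_*$, we obtain
\[
E'\le-F+CE\quad\text{whenever }t\le t_*\text{ and }E\le1\,.
\]
Each interval $[t-1,t]$ contains a time at which $E\le\int_{t-1}^tE$. So Gr\"onwall's inequality shows that $E\to0$ as $t\to-\infty$, and then also $\int_{t-1}^tF\to0$. Hence $\max|\kappa|\to0$ along some sequence $t_j\to-\infty$.

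For large $j$, the arc $\Gamma_{t_j}$ satisfies $|\kappa|\Lambda<\min\{1,\theta_0\}$. It is therefore taut, and $d\ge h_0\psi$ on it by Lemma \ref{lem:turning}. Lemmas \ref{lem:taut} and \ref{lem:barrier} and Proposition \ref{prop:curvature}, applied from time $t_j$, now give tautness and the bounds for $d$ and $|\kappa|L$ at all times. All derivatives of $\kappa$ are then bounded on $(-\infty,t_*]$. Since $E\to0$, the solution subconverges to critical chords. These have length at most $\diam\Omega$, and $L$ is non-increasing.
\end{proof}

\subsection{Forwards convergence}

\begin{proposition}\label{prop:forwards}
If $\omega=\infty$, then $\Gamma_t$ subconverges to critical chords as $t\to\infty$. If $\omega<\infty$, then $\Gamma_t$ contracts to a point $z\in\pd\Omega$ and $(\Gamma_t-z)/\sqrt{2(\omega-t)}$ subconverges to unit semicircles.
\end{proposition}
\begin{proof}
By \eqref{eq:short}, $(L^2)'\le-18$ once $L\le L_0$. So if $\omega=\infty$, then $L>L_0$ for all time, and $\kappa$ is bounded along with all of its derivatives. Since $E$ is integrable, it tends to zero, and the first claim follows.

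If $\omega<\infty$, then $L\to0$ by Proposition \ref{prop:curvature}, and $18\le-(L^2)'\le C$ near $\omega$. Thus $L$ is comparable to $\sqrt{\omega-t}$ and $|\kappa|\le C/\sqrt{\omega-t}$. Integrating the speed, we find that $\Gamma_t$ lies within $C\sqrt{\omega-t}$ of a point $z\in\pd\Omega$. Any sequence of parabolic blow-ups about $(z,\omega)$ therefore has a subsequence which converges smoothly to an ancient solution in a halfspace, say $\{x_n>0\}$. The limit contracts to the origin at time zero and satisfies $x_n\ge c\psi$, $|\kappa|L\le C$ and the non-strict form of \eqref{eq:taut}.

Letting $x$ tend to infinity in \eqref{eq:taut}, we see that $\kappa\in\operatorname{span}\{T,e_n\}$ and $\inner{\kappa}{e_n}\le0$ on the limit. So $\inner{T}{e_n}$ decreases from $1$ to $-1$, and the horizontal part of $T$ has constant direction on the interval where it is non-zero. Each timeslice is therefore a convex planar arc which turns through the angle $\pi$. Reflection in $\{x_n=0\}$ gives an ancient flow of closed convex planar curves, whose plane is constant in time by uniqueness of the flow. By \cite{DHS}, such a flow is a shrinking circle or an Angenent oval. The oval is excluded because $|\kappa|L$ is unbounded on it.
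\end{proof}

\subsection{The linearized problem}

At a critical chord of length $\ell$, the linearization of the flow is
\begin{equation}\label{eq:linear}
V_t=V_{ss}\,,\qquad V_s(0)=-SV(0)\,,\qquad V_s(\ell)=SV(\ell)\,,
\end{equation}
where $V$ takes values in the $(n-1)$-dimensional normal space. With these boundary conditions, $-\pd_s^2$ is the self-adjoint operator associated with the form
\[
Q(V)\doteqdot\int_0^\ell|V_s|^2ds-\inner{SV}{V}(0)-\inner{SV}{V}(\ell)\,.
\]
Zero may be an eigenvalue. However, convexity of $\Omega$ always provides a spectral gap higher up.

\begin{lemma}\label{lem:gap}
Exactly $2n-2$ eigenvalues, counted with multiplicity, are less than or equal to $(\pi/\ell)^2$. If $V$ lies in the sum $\mathcal E$ of their eigenspaces and vanishes at both endpoints, then $V=0$.
\end{lemma}
\begin{proof}
Such a field $V$ satisfies $\int|V_s|^2=Q(V)\le(\pi/\ell)^2\int|V|^2$. By the equality case of Wirtinger's inequality, $V=\sin(\pi s/\ell)V_0$ for a constant vector $V_0$. The boundary condition then forces $V_0=0$. In particular, $\dim\mathcal E\le2n-2$. Conversely, since $S\ge0$, we have $Q(V)\le(\pi/\ell)^2\int|V|^2$ on the $(2n-2)$-dimensional space of fields $V_0+\cos(\pi s/\ell)V_1$. So $\dim\mathcal E\ge2n-2$.
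\end{proof}

\subsection{Uniqueness}\label{ssec:uniqueness}

\begin{proposition}\label{prop:uniqueness}
There is $\delta(\Omega)>0$ such that two solutions on $(-\infty,0]$ which satisfy $|\kappa|\le\delta$ and have the same endpoints at time zero coincide.
\end{proposition}
\begin{proof}
If not, there are pairs of distinct solutions $\Gamma^j_t$ and $\widetilde\Gamma^j_t$ which satisfy $|\kappa|\le1/j$ and have common endpoints $p_j,q_j$ at time zero. For large $j$, their lengths lie between $L_0$ and $\diam\Omega$. So any sequence of their timeslices, with $j\to\infty$, subconverges to critical chords. We pass to subsequences freely, and assume that $|p_j-q_j|\to\ell_0>0$.

The lengths of both solutions converge to $\ell_0$ uniformly in $t\le0$. Otherwise, by the intermediate value theorem, every number in some interval would be the length of a critical chord. These lengths are critical values of the smooth function $\ell:M\to\R$, so this would contradict Sard's theorem.

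The critical chords of length $\ell_0$ form a compact set, on which the eigenvalues vary continuously. By Lemma \ref{lem:gap}, we can therefore fix $\mu>(\pi/\ell_0)^2$ which is smaller than the $(2n-1)$-st eigenvalue of each of them.

Let $\varrho_j(t)$ be the Hausdorff distance between $\Gamma^j_t$ and $\widetilde\Gamma^j_t$. It is bounded, so $\ee^{\mu t}\varrho_j(t)$ attains a positive maximum at some $t_j\le0$. If $t_j$ is bounded, set $I\doteqdot(-\infty,0]$. If $t_j\to-\infty$, translate time so that $t_j$ becomes zero, and set $I\doteqdot\R$. In either case there are $m_j\in(0,\diam\Omega]$ such that
\begin{equation}\label{eq:weighted}
\varrho_j(t)\le m_j\ee^{-\mu t}
\end{equation}
wherever the solutions are defined, with equality at a time in a fixed compact subset of $I$.

The two sequences of solutions converge smoothly, on compact subsets of $I$, to stationary chords of length $\ell_0$. These chords coincide: in the first case they have the same endpoints, and in the second we may let $t\to+\infty$ in the limit of \eqref{eq:weighted}. So on each compact subset of $I$, and for large $j$, the solutions are graphs $u_j$ and $\tilde u_j$ in a fixed chart about this chord. They tend smoothly to zero, and $\varrho_j(t)$ is comparable to $\max|u_j-\tilde u_j|(\cdot,t)$, with constants depending only on the chart.

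By \eqref{eq:graph}, the quotient $(u_j-\tilde u_j)/m_j$ solves a linear parabolic system with Neumann boundary condition, whose coefficients converge smoothly to those of the linearization at $u=0$. It is locally bounded by \eqref{eq:weighted}. By the Schauder estimates, it converges smoothly on compact subsets of $I$. The normal variation field corresponding to the limit is a solution $V$ of \eqref{eq:linear} on $I$ with
\[
|V|\le C\ee^{-\mu t}\,,
\]
and $V\not\equiv0$ by the equality in \eqref{eq:weighted}.

The component of $V$ in the eigenspace of an eigenvalue $\mu_k$ is proportional to $\ee^{-\mu_kt}$. Letting $t\to-\infty$, we see that it vanishes if $\mu_k>\mu$. So $V(\cdot,t)\in\mathcal E$. If $I=\R$, then letting $t\to+\infty$ removes the remaining components. If $I=(-\infty,0]$, then $V(\cdot,0)$ vanishes at both endpoints, so $V(\cdot,0)=0$ by Lemma \ref{lem:gap}, and again all components vanish. This contradicts $V\not\equiv0$.
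\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
The solution constructed in \cite[Theorem 1.1]{BL} converges smoothly to a diameter as $t\to-\infty$, and its endpoints are never antipodal. It is also a solution in $B^n$. By continuity, there is $\eta>0$ such that the distance between its endpoints takes each value in $(2-\eta,2)$ at a time up to which $|\kappa|\le\delta$. Rotations act transitively on the unordered pairs of points of $\pd B^n$ at a given distance.

Let $\{\Gamma_t\}$ be any ancient solution in $B^n$. By Proposition \ref{prop:backwards}, there is a time $t_0$ up to which $|\kappa|\le\delta$ and at which the endpoints are more than $2-\eta$ apart. So there is either a diameter, or a rotated and time-translated Bourni--Langford solution, which has the same endpoints at $t_0$ and satisfies $|\kappa|\le\delta$ for $t\le t_0$. The two agree for $t\le t_0$ by Proposition \ref{prop:uniqueness}, and for $t\ge t_0$ by uniqueness for the initial value problem.
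\end{proof}

Once backwards convergence is known, the nondegenerate case reduces to invariant manifold theory (cf.\ \cite{CM,BF}).

\begin{proposition}\label{prop:Morse}
Part {\upshape(v)} of Theorem \ref{thm:general} holds.
\end{proposition}
\begin{proof}
The critical points of $\ell$ are the pairs of endpoints of critical chords. They form a compact subset of $M$, by \eqref{eq:short}, so there are finitely many. The set of backwards limits of an ancient solution is connected, so it consists of one chord.

At a critical chord, the Hessian of $\ell$ is
\[
(v,w)\mapsto\frac{|w-v|^2}\ell-\inner{Sv}{v}-\inner{Sw}{w}.
\]
This is the value of $Q$ on the affine field with boundary values $v$ and $w$. The affine fields are $Q$-orthogonal to the fields which vanish at both endpoints, and $Q$ is positive definite on the latter. So $Q$ has no kernel, and its index is the index $k$ of $\ell$. That is, the chord is a hyperbolic equilibrium of \eqref{eq:graph} with a $k$-dimensional unstable eigenspace $\mathcal U$.

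By the unstable manifold theorem \cite{LPS}, the solutions on $(-\infty,0]$ which stay sufficiently near such an equilibrium tend to it exponentially and are determined by their values at time zero. Near the equilibrium, these values form a $C^1$ graph over $\mathcal U$ which is tangent to $\mathcal U$. Since the nonlinear terms are of higher order, the $L^2$-norm of the projection to $\mathcal U$ is strictly increasing along non-stationary solutions in a small part of this graph. Assign to each non-stationary solution which emanates from the chord its projection at the first time this norm reaches a fixed small value. This gives a bijection, modulo time translation, onto a sphere in $\mathcal U$.
\end{proof}

In an ellipsoid with semi-axes $a_1>\dots>a_n$, the critical chords are the axes. The $i$-th has length $2a_i$, and $S$ has the eigenvalues $a_i/a_j^2$, $j\ne i$, at its ends. Taking $w=\pm v$ in the Hessian shows that it is nondegenerate, of index $(n-1)+(n-i)$. This gives the list in the introduction.

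\section{Supplement: non-uniqueness at later times}\label{sec:example}

To prove Theorem \ref{thm:example}, we shave a little off the ball near the ends of a diameter, so that the endpoints of two Bourni--Langford solutions are steered across each other's paths. Let $\lambda>0$ solve $\lambda\tanh\lambda=1$. We use the fact \cite[\S3]{BL} that the Bourni--Langford solution, as a graph over its limiting diameter, is even in $x$ and satisfies $\ee^{-\lambda^2t}y(x,t)\to A\cosh(\lambda x)$ uniformly as $t\to-\infty$, for some $A>0$. Since the height solves the heat equation on $\Gamma_t$ with a Robin condition, the Schauder estimates make this convergence smooth.

\subsection{A model problem}

Let $H:\R^2\to[0,\infty)$ be smooth, convex and Lipschitz, and zero near the origin. The domains
\[
\Omega_\e\doteqdot\big\{(x,y,z)\in\R\times\R^2\times\R^{n-3}:x^2+|y|^2+|z|^2+2\e^2H(y/\e)<1\big\}
\]
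are smooth and uniformly convex, and they converge to $B^n$ in $C^1$ as $\e\to0$. Given $a\in\R^2\setminus\{0\}$, let $V^a:[-1,1]\times\R\to\R^2$ be the solution of
\begin{equation}\label{eq:model}
V_t=V_{xx}\,,\qquad\pm V_x=V+DH(V)\ \text{ at }x=\pm1
\end{equation}
which equals $\ee^{\lambda^2t}\frac{\cosh(\lambda x)}{\cosh\lambda}a$ for very negative $t$. It is even in $x$, and it exists for all time because $DH$ is bounded. Write $y^a(t)\doteqdot V^a(1,t)$ and $X_\e(V)\doteqdot(1-\e^2|V|^2-2\e^2H(V))^{1/2}$.

\begin{lemma}\label{lem:model}
Let $J$ be a compact time interval. For small $\e$ there is an ancient solution in $\Omega_\e$ which, at early times, is a Bourni--Langford solution in the plane spanned by the $x$-axis and $a$, and whose endpoints for $t\in J$ are $(\pm X_\e(y_\e(t)),\e y_\e(t),0)$, where $y_\e\to y^a$ uniformly on $J$ as $\e\to0$.
\end{lemma}
\begin{proof}
A graph $x\mapsto(x,\e V(x,t),0)$ is a solution in $\Omega_\e$ if
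\[
V_t=\frac{V_{xx}}{1+\e^2|V_x|^2}\,,\qquad\pm V_x=\frac{V+DH(V)}{X_\e(V)}\ \text{ at }x=\pm X_\e(V)\,.
\]
In the variable $\xi=x/X_\e(V)$, this is a quasilinear parabolic problem on $[-1,1]$ which depends smoothly on $\e$ and reduces to \eqref{eq:model} at $\e=0$.

The domain $\Omega_\e$ agrees with $B^n$ in $\{|y|<c\e\}$, for some $c>0$. Place the Bourni--Langford solution in the stated plane, and translate it in time so that $y/\e$ converges smoothly to $V^a$ at a fixed, very negative time $t_0$ as $\e\to0$. Up to $t_0$ it lies in $\{|y|<c\e\}$, so it is a solution in $\Omega_\e$. Continue it as such. It remains even in $x$ by uniqueness, and the claim follows from continuous dependence on the initial data and on $\e$.
\end{proof}

\subsection{Crossing paths}

Define affine functions on $\R^2$ by
\[
f_0\doteqdot0\,,\qquad f_1\doteqdot y_1-y_2-1\,,\qquad f_2\doteqdot4y_1+y_2-11\,,\qquad f_3\doteqdot18(y_2-1)\,.
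\]
Their gradients are $g_0=0$, $g_1=(1,-1)$, $g_2=(4,1)$ and $g_3=(0,18)$. Let $G\doteqdot\max_if_i$, let $G_K$ be its mollification at scale $1/K$, and take $H\doteqdot KG_K$ for large $K$. We follow the paths $y^a$ and $y^b$, where $a\doteqdot(0,-1)$ and $b\doteqdot(1,1)$.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $\phi_j$, $j\ge0$, be the normalized eigenfunctions of $-\pd_x^2$ on $[0,1]$ with $\phi'(0)=0$ and $\phi'(1)=\phi(1)$, and let $\mu_j$ be the eigenvalues. Duhamel's formula gives
\begin{equation}\label{eq:Duhamel}
y^a(t)=\ee^{\lambda^2t}a+K\int_{-\infty}^tk(t-t')DG_K(y^a(t'))\,dt'\,,\qquad k(t)\doteqdot\sum_{j\ge0}\phi_j(1)^2\ee^{-\mu_jt}\,.
\end{equation}
Since $\mu_0=-\lambda^2$, the positive function $\ee^{-\lambda^2t}k(t)$ is decreasing. Since $\sqrt{\mu_j}-j\pi\to0$ and $\phi_j(1)^2\to2$, we have $\sqrt{\pi t}\,k(t)\to1$ as $t\to0$.

\emph{Step 1: the limit $K\to\infty$.} In a fixed neighbourhood $U$ of the segments $[0,a]$ and $[a,a+5g_1]$, we have $G_K=\varphi(f_1)$, where $\varphi$ is convex, $\varphi'=0$ on $(-\infty,-2/K]$ and $\varphi'=1$ on $[2/K,\infty)$. As long as $y^a$ stays in $U$, \eqref{eq:Duhamel} gives
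\[
y^a(t)=\ee^{\lambda^2t}a+m(t)g_1\quad\text{with }m\ge0\,,\qquad f_1(y^a(t))=\ee^{\lambda^2t}-1+2m(t)\,.
\]
Moreover, $f_1(y^a)$ is increasing during this time, because $\inner{V^a_t}{g_1}$ solves the heat equation with a linear Robin condition and is positive at early times.

Let $t_K$ be the first time at which $f_1(y^a)=2/K$. Since $m=0$ while $\ee^{\lambda^2t}-1\le-2/K$, we have $m\le2/K$ up to time $t_K$. So the path stays in $U$ until then, and $\ee^{\lambda^2t_K}=1+O(1/K)$. For $t\ge t_K$, the times $t'\le t_K$ contribute at most $\ee^{\lambda^2(t-t_K)}m(t_K)|g_1|$ to the second term of \eqref{eq:Duhamel}. Hence $Y_K(\tau)\doteqdot y^a(t_K+\tau/K^2)$ satisfies
\[
Y_K(\tau)=a+\int_0^\tau\frac{DG_K(Y_K(\sigma))}{\sqrt{\pi(\tau-\sigma)}}\,d\sigma+o(1)
\]
as $K\to\infty$, locally uniformly in $\tau\ge0$. Along a subsequence, $DG_K(Y_K)$ converges weak$^*$ in $L^\infty$ to some $g$, and $Y_K$ converges locally uniformly to
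\begin{equation}\label{eq:Abel}
Y(\tau)=a+\int_0^\tau\frac{g(\sigma)}{\sqrt{\pi(\tau-\sigma)}}\,d\sigma\,,\qquad g\in\conv\{g_i:f_i(Y)=G(Y)\}\ \text{ a.e.}
\end{equation}
Write $r\doteqdot2\sqrt{\tau/\pi}$ for the integral of the kernel. After $t_K$ we have $DG_K(y^a)=g_1$ for as long as the path stays in $U$. So $g=g_1$ and $Y=a+rg_1$ for $r\le5$.

The same argument applies to $y^b$, with $f_3$ in place of $f_1$. Since $f_1,f_2<G$ on $[0,b]$ and on the whole ray $\{b+rg_3:r\ge0\}$, its limit path is this ray, $\{1\}\times[1,\infty)$.

\emph{Step 2: the path $Y$ turns back.} For $g\in\conv\{g_1,g_2,g_3\}$ we have
\[
\inner{g_2}{g}\ge3\quad\text{and}\quad\inner{g_2-g_1}{g}\ge1\,.
\]
So, as long as $g$ stays in this triangle, \eqref{eq:Abel} gives
\[
f_2(Y)\ge3r-12\quad\text{and}\quad(f_2-f_1)(Y)\ge r-12\,.
\]
The first inequality keeps $f_2(Y)\ge3>f_0$ for $r\ge5$. By continuity, $g$ therefore stays in the triangle for all time. The second then shows that $g\in\conv\{g_2,g_3\}$ for $r>12$. On this segment $\inner{g_3-g_2}{g}\ge1$, so $(f_3-f_2)(Y)\to\infty$, and eventually $g=g_3$. The first components of $a$ and $g_3$ vanish, so \eqref{eq:Abel} shows that the first component of $Y$ tends to zero as $\tau\to\infty$.

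\emph{Step 3: conclusion.} For $r\ge5$, the path $Y$ runs from $(5,-6)$ into $\{y_1<\frac12\}$ without leaving $\{f_2\ge3\}$. In particular, it satisfies $y_2\ge6$ whenever $y_1\le2$. So, for a large $R$, a compact piece of it crosses the rectangle $[\frac12,2]\times[2,R]$ from right to left, starting and ending outside the rectangle and avoiding the top and bottom sides. The ray $\{1\}\times[1,\infty)$ crosses the same rectangle from bottom to top. Any two paths which are uniformly close to these pieces must intersect.

Fix $K$ large, and then take $\e$ small in Lemma \ref{lem:model}. We obtain two ancient solutions in $\Omega_\e$ whose right endpoints pass through a common point, possibly at different times. By symmetry, their left endpoints agree at those times too. Translate each solution so that this happens at time zero. The two solutions are distinct, since they span different planes at early times.
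\end{proof}

\end{document}
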